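# From bookmaking to bandits: the sharp minimax pseudo-regret for every number of arms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading constant of the minimax pseudo-regret of the adversarial $K$-armed bandit, for every $K\ge2$. With rewards in $[0,1]$, horizon $T$ and an adaptive adversary, the minimax pseudo-regret is
$$\tfrac12\beta_K\sqrt T+O\big(K\log(2+T/K)\big),$$
where $\beta_K$ is the largest zero of the Hermite polynomial $\mathrm{He}_K$ and the implied constant is absolute. For fixed $K$, this is asymptotically half the regret of the online bookmaking game. To the same precision, we find all achievable vectors of regrets against the individual arms, and show that Thompson sampling has optimal worst-case Bayesian regret. We also give a simple algorithm with pseudo-regret at most $\sqrt{KT}$ for all $K$ and $T$. The constant $1$ in this bound cannot be improved.

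## 1. Introduction

### 1.1 The problem

There are $K\ge2$ arms and $T\ge1$ rounds, both known to the learner. In round $t$, an adversary chooses rewards $X_t\in[0,1]^K$ as a possibly randomized function of the past. Simultaneously, the learner draws an arm $I_t$ from a distribution determined by its past actions and observations. It then observes only $X_{t,I_t}$. Put
$$\mathrm{Reg}_i=\mathbb E\sum_{t=1}^T(X_{t,i}-X_{t,I_t}),\qquad R_{K,T}=\inf_{\text{learner}}\ \sup_{\text{adversary}}\ \max_i\mathrm{Reg}_i .$$
This is the standard minimax pseudo-regret against an adaptive adversary [2, 7, 22]. Let $R^{\rm obl}_{K,T}\le R_{K,T}$ be the same quantity for oblivious adversaries, which fix all rewards in advance.

### 1.2 Previous results

**Bandits.** Auer, Cesa-Bianchi, Freund and Schapire [3] proved the lower bound $\frac1{20}\min(\sqrt{KT},T)$. Optimizing their argument gives $(\frac14-o(1))\sqrt{KT}$ when $K$ and $T/K$ are large (see [7, Ch. 3]). Audibert and Bubeck [2] proved that the order $\sqrt{KT}$ is attainable.

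The best upper bound we know of is $\sqrt{2KT}$, proved nonconstructively by Lattimore and Szepesvári [17] through an analysis of Thompson sampling. Zimmert and Lattimore [21] gave an efficient algorithm with regret $\sqrt{2KT}+48K$ and raised the problem of removing the additive term. Both bounds are stated for oblivious adversaries.

Lattimore [16] studied the trade-off between regrets against different arms, up to constant or logarithmic factors. PDE methods have given sharp asymptotics for the symmetric two-armed Bernoulli bandit [15], and bounds under partial monitoring [5]. To our knowledge, $\lim_T R_{K,T}/\sqrt T$ was not known for any $K\ge2$. Even with full information, the corresponding constant is known only for at most five experts (see [8, 9, 11]).

**Bookmaking.** In the game of Bhatt, Ordentlich and Sabag [6], a bookmaker posts probabilities $r_t$ on $K$ outcomes. A unit bet on outcome $j$ adds $1/r_t(j)$ to the payout owed on $j$, and the bookmaker minimizes the largest final payout. They proved that the value for $K=2$ is $T+\sqrt T$, and suggested that other important problems should share the structure of their solution. Tal and Sabag [20] solved the game for all $K$. For fixed $K$, its value is $T+(\beta_K+o(1))\sqrt T$.

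Here $\beta_K$ is the largest zero of $\mathrm{He}_K$, defined by $\mathrm{He}_0=1$, $\mathrm{He}_1=\zeta$ and $\mathrm{He}_K=\zeta\,\mathrm{He}_{K-1}-(K-1)\mathrm{He}_{K-2}$. We use the classical facts [19]
$$\sqrt{K-1}\le\beta_K\le2\sqrt{K-1},\qquad \beta_K/\sqrt K\to2 .$$

### 1.3 New results

Throughout, let
$$\mathcal E=K+\tfrac32K\ln(1+T/K).$$

**Theorem 1 (minimax pseudo-regret).** For all $K\ge2$ and $T\ge1$,
$$\Big|R_{K,T}-\tfrac12\beta_K\sqrt T\Big|\le\mathcal E .$$

Thus $R_{K,T}\sim\frac12\beta_K\sqrt T$ whenever $T/K\to\infty$, whether or not $K$ is fixed. The first constants are as follows.

| $K$ | 2 | 3 | 4 | 5 | large |
|---|---|---|---|---|---|
| $\lim_T R_{K,T}/\sqrt T$ | $\frac12$ | $\frac{\sqrt3}2$ | $\frac12\sqrt{3+\sqrt6}$ | $\frac12\sqrt{5+\sqrt{10}}$ | $\sim\sqrt K$ |

The learner and the adversary in the proof are both explicit. The adversary uses rewards in $\{0,1\}$ and does not need to know the learner's algorithm.

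To state the finer results, define for $S\subseteq[K]$, $\tau>0$ and $v\in\mathbb R^K$
$$P_S(\tau,v)=\sum_{\mathcal M}(-\tau)^{|\mathcal M|}\prod_{i\in S\text{ unmatched by }\mathcal M}v_i ,$$
where $\mathcal M$ ranges over all matchings of the complete graph on $S$. Write $P=P_{[K]}$. Let $\Delta$ be the probability simplex on $[K]$ and $\Delta^\circ$ its relative interior. Define
$$\Phi(\tau,x)=\text{the largest real zero of }\ \zeta\mapsto P(\tau,\zeta\mathbf 1-x),$$
$$\mathcal F=\{v\in\mathbb R^K:\Phi(1,-v)\le0\},\qquad H(p)=\inf_{x\in\mathbb R^K}\{\Phi(1,x)-\langle p,x\rangle\}\quad(p\in\Delta).$$

**Theorem 2 (the Pareto frontier).** If $v\in\mathcal F$, some learner guarantees $\mathrm{Reg}_i\le\frac12v_i\sqrt T+\mathcal E$ for every arm $i$ and every adversary. Conversely, if some learner guarantees $\mathrm{Reg}_i\le\frac12v_i\sqrt T-\mathcal E$ for every $i$ and every adversary, then $v\in\mathcal F$.

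The boundary of $\mathcal F$ is the positive part of $v_1v_2=1$ for two arms, and of $v_1v_2v_3=v_1+v_2+v_3$ for three.

A *Bayesian environment with prior $p$* draws a hidden arm $A\sim p$ and then runs an adversary that depends on $A$. The Bayesian regret is $\mathbb E\sum_t(X_{t,A}-X_{t,I_t})$. This covers every prior on reward tables or on stochastic bandits, with $A$ the best arm. *Thompson sampling* draws $I_t$ from the current posterior of $A$.

**Theorem 3 (Thompson sampling).** In every Bayesian environment with prior $p$, Thompson sampling has Bayesian regret at most $\frac12H(p)\sqrt T+2\mathcal E$. For every $p\in\Delta^\circ$, there is an environment with prior $p$ in which every learner has Bayesian regret at least $\frac12H(p)\sqrt T-\mathcal E$.

**Theorem 4 (the best universal constant).** An explicit algorithm has pseudo-regret at most $\sqrt{KT}$ for all $K$ and $T$. Moreover, $\sup_{K,T}R_{K,T}/\sqrt{KT}=1$.

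**Scope.** All our upper bounds apply to oblivious adversaries. The matching lower bounds use adaptivity, and we do not determine the oblivious constant. Section 7 locates it within a factor of two for large $K$.

### 1.4 The idea

The bookmaker's increment $e_j/r(j)$ is the importance-weighted estimate of a unit reward. Suppose a bandit learner samples from $p=\nabla_x\Phi$ and updates $x$ by $\pm e_j/p_j$. To second order, it pays the same cost as the bookmaker, namely $\frac12\sum_j\partial_j^2\Phi/\partial_j\Phi$.

Our potential makes this cost exactly equal to $\partial_\tau\Phi$. The polynomial $P$ that defines it is a scaling limit of the frontier polynomials of [6, 20].

The main new step is the lower bound. We represent $\Phi$ as the top eigenvalue of a matrix indexed by a tree. We then construct the adversary's rewards by splitting the top eigenvector with a coordinatewise rotation.

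We use several known ideas. $P$ is the matching polynomial of Heilmann and Lieb [13], and the tree is Godsil's path tree [10]. The learner is a gradient-based algorithm as in [1], with uniform exploration as in [3]. Controlling a posterior by splitting goes back to Aumann and Maschler [4]. Identity (10) below is the discrete ground-state representation (see [12, 14]). The analysis of Thompson sampling follows the pattern of [17, 21]. No result on bookmaking is used in the proofs.

## 2. The potential

Write $S-j$ for $S\setminus\{j\}$, and let $D=\sum_i\partial/\partial v_i$. Directly from the definition, for $j\in S$,
$$\frac{\partial P_S}{\partial v_j}=P_{S-j},\qquad P_S=v_jP_{S-j}-\tau\sum_{k\in S-j}P_{S-j-k},\qquad \partial_\tau P=-\tfrac12D^2P. \tag{1}$$
In particular, $P(1,\zeta\mathbf 1)=\mathrm{He}_K(\zeta)$. We write $\partial_j\Phi$ for $\partial\Phi/\partial x_j$.

**Lemma 1.** The function $\Phi$ is well defined and smooth. For every proper subset $S\subset[K]$ and every $\zeta\ge\Phi(\tau,x)$, we have $P_S(\tau,\zeta\mathbf 1-x)>0$. Moreover, $\nabla_x\Phi\in\Delta^\circ$ and
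$$\partial_\tau\Phi=\frac12\sum_{j=1}^K\frac{\partial_j^2\Phi}{\partial_j\Phi}. \tag{2}$$

*Proof.* Each $P_S(\tau,\zeta\mathbf 1-x)$ is monic in $\zeta$. Set $\lambda_\emptyset=-\infty$. We show by induction that, for nonempty $S$, this polynomial has a largest real zero $\lambda_S$, and that $\lambda_S>\lambda_{S-j}$ for all $j\in S$.

This is clear for singletons. If $|S|\ge2$, then at $\zeta=\lambda_{S-j}$ the induction hypothesis and (1) give $P_S=-\tau\sum_kP_{S-j-k}<0$. So $P_S$ has a zero to the right of $\lambda_{S-j}$. This proves existence and the positivity claim.

At $v=\Phi\mathbf 1-x$ we therefore have $DP=\sum_jP_{[K]-j}>0$. The implicit function theorem gives a smooth local branch of zeros, along which all proper $P_S$ stay positive. This branch remains the largest zero, because
$$P(\tau,v+s\mathbf 1)=\sum_Ss^{K-|S|}P_S(\tau,v)>0\qquad(s>0).$$

Differentiating $P(\tau,\Phi\mathbf 1-x)=0$ gives
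$$p_j:=\partial_j\Phi=\frac{P_{[K]-j}}{DP},\qquad \partial_\tau\Phi=\frac{D^2P}{2DP}.$$
Hence $p\in\Delta^\circ$. Since $P$ is affine in $v_j$, differentiating twice in $x_j$ gives
$$(DP)\,\partial_j^2\Phi=2p_j\,DP_{[K]-j}-p_j^2\,D^2P .$$
Divide by $p_j$ and sum over $j$. The right side becomes $D^2P$, which proves (2). ∎

The definition, and Lemma 1 applied to singletons, give
$$\Phi(\tau,x)>\max_ix_i,\qquad \Phi(\tau,x+c\mathbf 1)=\Phi(\tau,x)+c,\qquad \Phi(\tau,x)=\sqrt\tau\,\Phi(1,x/\sqrt\tau).$$
Also $\Phi(1,0)=\beta_K$. Thus $0\le H\le\beta_K$, and $H$ is concave as an infimum of affine functions. By scaling,
$$\Phi(\tau,x)\ge\langle\pi,x\rangle+\sqrt\tau H(\pi)\qquad\text{for all }\pi\in\Delta. \tag{3}$$

### The path tree

Fix an arm $j$. Let $\mathcal T_j$ be the tree whose vertices are the sequences $u$ of distinct arms that start with $j$. Each sequence is adjacent to its extensions by one arm. The *label* $\ell(u)$ is the last arm of $u$. The root $o=(j)$ is the only vertex with label $j$.

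Let $B$ be the adjacency matrix of $\mathcal T_j$, and put
$$M=\operatorname{diag}(x_{\ell(u)})+\sqrt\tau\,B .$$
The *label distribution* of a unit vector $\phi$ is $\pi_i=\sum_{u:\ell(u)=i}\phi_u^2$.

**Lemma 2.** Let $\lambda=\Phi(\tau,x)$ and $p=\nabla_x\Phi(\tau,x)$.

(a) The largest eigenvalue of $M$ is $\lambda$. It is simple and has a positive unit eigenvector $\psi$ with label distribution $p$.

(b) Every unit vector $\phi$ with label distribution $\pi$ satisfies $\phi^\top B\phi\le H(\pi)$.

(c) We have
$$\psi^\top B\psi=H(p),\qquad \lambda=\langle p,x\rangle+\sqrt\tau H(p),\qquad \partial_\tau\Phi=\frac{H(p)}{2\sqrt\tau}.$$

(d) For each $\tau$, every point of $\Delta^\circ$ equals $\nabla_x\Phi(\tau,x)$ for some $x$.

*Proof.* Put $f_u(\zeta)=\tau^{(|u|-1)/2}P_{[K]\setminus u}(\tau,\zeta\mathbf 1-x)$. At each vertex $u$, apply the recursion in (1) to the set $([K]\setminus u)\cup\{\ell(u)\}$ and the arm $\ell(u)$. This gives
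$$(\zeta-M)f(\zeta)=P(\tau,\zeta\mathbf 1-x)\,e_o. \tag{4}$$
By Lemma 1, $f(\lambda)$ is a positive eigenvector. By Perron–Frobenius, $\lambda$ is the largest eigenvalue and is simple. First-order perturbation of a simple eigenvalue gives
$$\partial_i\Phi=\sum_{\ell(u)=i}\psi_u^2,\qquad \partial_\tau\Phi=\frac{\psi^\top B\psi}{2\sqrt\tau}.$$
This proves (a).

Since (a) holds for all parameters, the Rayleigh principle gives $\Phi(1,x')\ge\langle\pi,x'\rangle+\phi^\top B\phi$ for every $x'$. This proves (b).

Next, $\lambda=\langle p,x\rangle+\sqrt\tau\,\psi^\top B\psi$, so (3) gives $\psi^\top B\psi\ge H(p)$. Together with (b), this proves (c).

For (d), let $\pi\in\Delta^\circ$. The function $\Phi(\tau,x)-\langle\pi,x\rangle$ is invariant under adding multiples of $\mathbf 1$, and is at least $(\min_i\pi_i)(\max_ix_i-\min_ix_i)$. It therefore attains its minimum, and there $\nabla_x\Phi=\pi$. ∎

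By symmetry and (c) at $x=0$, the uniform distribution has $H=\beta_K$.

At a point $(\tau,x)$ with $p=\nabla_x\Phi$, define
$$a_j=\frac{\partial_j^2\Phi}{2p_j^2},\qquad \eta_j=\frac1{\sqrt{\tau p_j}} .$$
By (2) and Lemma 2(c),
$$\sum_jp_ja_j=\frac{H(p)}{2\sqrt\tau},\qquad \sum_jp_j\eta_j^2=\frac K\tau. \tag{5}$$
The first sum will produce the main term, and the second the error. Part (a) of the next lemma is used by the learner, and part (b) by the adversary.

**Lemma 3.** Fix $j$, and let $\psi$ be the eigenvector on $\mathcal T_j$.

(a) We have $0<a_j\le\eta_j$. If $\eta_j|z|<1$, then
$$\Phi\Big(\tau,x+\frac z{p_j}e_j\Big)\le\Phi(\tau,x)+z+\frac{a_jz^2}{1-\eta_j|z|}.$$

(b) There are real numbers $(\gamma_u)_{u\in\mathcal T_j}$ with $\gamma_o=0$ such that
$$\sum_u\psi_u^2\gamma_u=a_j,\qquad \sum_u\psi_u^2\gamma_u^2\le\eta_j^2,\qquad \frac{\sqrt\tau}2\sum_{u,u'}B_{uu'}\psi_u\psi_{u'}(\gamma_u-\gamma_{u'})^2=a_j .$$

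*Proof.* A bar denotes deletion of the root coordinate, or of the root row and column. Let $b$ be the root column of $M$ without its root entry.

The matrix $\lambda-M$ is positive semidefinite, and its kernel is spanned by $\psi$, with $\psi_o\ne0$. Hence $\lambda-\bar M$ is positive definite. Put $G=(\lambda-\bar M)^{-1}$. Since $\psi_o^2=p_j$, the eigenvector equation gives $\bar\psi=\sqrt{p_j}\,Gb$.

Let $Q(\zeta)=P_{[K]-j}(\tau,\zeta\mathbf 1-x)$. The non-root rows of (4) say that $(\zeta-\bar M)\bar f=Q(\zeta)b$. By (1), $b^\top\bar f=\tau Q'(\zeta)$. Therefore
$$b^\top(\zeta-\bar M)^{-1}b=\tau\frac{Q'(\zeta)}{Q(\zeta)}=\tau\sum_{k=1}^{K-1}\frac1{\zeta-\rho_k}, \tag{6}$$
where the $\rho_k$ are the zeros of $Q$, with multiplicity. Each $\rho_k$ is a pole of the left side, so it is real and smaller than $\lambda$.

Put $g_k=\lambda-\rho_k>0$ and $w_k=\tau p_j/g_k^2$. Differentiating (6) at $\zeta=\lambda$ gives
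$$\bar\psi^\top G^n\bar\psi=\sum_kw_kg_k^{-n}\qquad(n=0,1,2). \tag{7}$$
The case $n=0$ says that $\sum_kw_k=1-p_j$. In particular $w_k\le1$, which means
$$1/g_k\le\eta_j. \tag{8}$$

(a) Let $s=\Phi(\tau,x+ze_j/p_j)-\lambda$. The polynomial $Q$ does not depend on $x_j$, so Lemma 1 at the new point gives $g_k+s>0$ for all $k$. By (1),
$$\lambda-x_j=\tau\sum_k\frac1{g_k},\qquad \lambda+s-x_j-\frac z{p_j}=\tau\sum_k\frac1{g_k+s}.$$
Subtracting and multiplying by $p_j$ gives
$$z=s\Big(p_j+\sum_k\frac{w_kg_k}{g_k+s}\Big)=s-s^2\sum_k\frac{w_k}{g_k+s}. \tag{9}$$
Expanding at $z=0$ shows that $a_j=\sum_kw_k/g_k$. By (8), $0<a_j\le\eta_j$. Equation (9) also shows that $s$ has the sign of $z$ and that $s\ge z$.

If $z\le0$, then $|s|\le|z|$ and $g_k+s\ge g_k(1-\eta_j|z|)$. The claim follows from (9).

If $z>0$, apply Jensen's inequality to the concave function $r\mapsto r/(1+r)$, with mass $w_k$ at $s/g_k$ and mass $p_j$ at $0$. Then (9) gives $z\ge s/(1+a_js)$. Since $a_jz<1$,
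$$s\le\frac z{1-a_jz}=z+\frac{a_jz^2}{1-a_jz}\le z+\frac{a_jz^2}{1-\eta_jz}.$$

(b) Let $\chi$ be the vector with $\chi_o=0$ and $\bar\chi=G\bar\psi$, and put $\gamma_u=\chi_u/\psi_u$. The first two claims follow from (7) and (8). For the third, expand the square and use $\sqrt\tau(B\psi)_u=(\lambda-x_{\ell(u)})\psi_u$:
$$\frac{\sqrt\tau}2\sum_{u,u'}B_{uu'}\psi_u\psi_{u'}(\gamma_u-\gamma_{u'})^2=\chi^\top(\lambda-M)\chi. \tag{10}$$
The right side equals $\bar\psi^\top G\bar\psi=a_j$. ∎

## 3. The learner

From now on we use centred rewards $y_{t,i}=2X_{t,i}-1\in[-1,1]$. This doubles every regret.

**Algorithm A.** Start from $x_1\in\mathbb R^K$. In round $t$, set $\tau=T-t+1$ and $p=\nabla_x\Phi(\tau,x_t)$. Draw $I=I_t$ from
$$q_j=\frac{p_j+1/\tau}{1+K/\tau},$$
and update
$$x_{t+1}=x_t+\frac{y_{t,I}}{p_I+1/\tau}\,e_I .$$

We have $P=\sum_m(-\tau)^m(2m-1)!!\,\sigma_{K-2m}(v)$, where $\sigma_n$ is the $n$th elementary symmetric polynomial. Each round therefore needs the largest zero of one polynomial of degree $K$, and polynomially many arithmetic operations.

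**Proposition 4.** For every adversary and every arm $i$, Algorithm A satisfies
$$\mathrm{Reg}_i\le\tfrac12\big(\Phi(T,x_1)-x_{1,i}\big)+\mathcal E.$$

*Proof.* Fix $t$, and let $\mathbb E_t$ condition on the past and on $y=y_t$. Put $Z=1+K/\tau$ and $\delta=1-1/Z=K/(\tau+K)$. Note that $q_j=p_j(1+\eta_j^2)/Z$.

If $I=j$, the update is $ze_j/p_j$ with $z=y_j/(1+\eta_j^2)$. Thus $\eta_j|z|\le\frac12$. By Lemma 3(a), the resulting increment $s_j$ of $\Phi(\tau,\cdot)$ satisfies
$$q_js_j\le\frac{p_j}Z\Big(y_j+\frac{a_j}{1-\eta_j+\eta_j^2}\Big)\le\frac{p_j}Z\big(y_j+a_j+\eta_j^2\big).$$
The last step uses $(1+\eta)(1-\eta+\eta^2)\ge1$ and $a_j\le\eta_j$. Summing over $j$ and using (5),
$$\mathbb E_t\Phi(\tau,x_{t+1})\le\Phi(\tau,x_t)+\frac{H(p)}{2Z\sqrt\tau}+\frac{\langle p,y\rangle}Z+\delta .$$

We have $1/(2Z\sqrt\tau)\le\sqrt{\tau+1}-\sqrt\tau$. By Lemma 2(c) and (3), the first two terms on the right sum to at most $\Phi(\tau+1,x_t)$. Also,
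$$\langle p,y\rangle/Z\le\langle q,y\rangle+\delta,\qquad \mathbb E_tx_{t+1,i}-x_{t,i}=y_i/Z\ge y_i-\delta .$$
So $W_t=\Phi(T-t+2,x_t)-x_{t,i}$ satisfies
$$y_i-\langle q,y\rangle\le W_t-\mathbb E_tW_{t+1}+\frac{3K}{\tau+K}.$$
Sum over $t$ and use $W_{T+1}\ge0$:
$$2\,\mathrm{Reg}_i\le\Phi(T+1,x_1)-x_{1,i}+3K\ln(1+T/K).$$
Finally, $\partial_\tau\Phi\le\beta_K/(2\sqrt\tau)$ gives $\Phi(T+1,x_1)\le\Phi(T,x_1)+\sqrt K$. ∎

## 4. The adversary

The next lemma constructs one round of rewards. Each arm has mean nearly $a_j$ when it is the hidden arm. Yet the learner's expected reward from playing it is negative enough to offset the information revealed.

**Lemma 5.** Let $\tau>0$ and $p\in\Delta^\circ$. Choose $x$ with $\nabla_x\Phi(\tau,x)=p$, and fix $j$. There are numbers $\mu_{j|i}\in(-1,1)$, $i\in[K]$, with the following property. Let $A\sim p$, let $y\in\{-1,1\}$ have conditional mean $\mu_{j|A}$, and let $p'$ be the posterior of $A$ given $y$. Then
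$$\mu_{j|j}\ge a_j-3\eta_j^2, \tag{11}$$
$$\mathbb Ey+\sqrt\tau\,\big(H(p)-\mathbb EH(p')\big)\le0. \tag{12}$$

*Proof.* Write $a=a_j$ and $\eta=\eta_j$. If $a\le3\eta^2$, take all $\mu_{j|i}=0$. Then $p'=p$ and both claims hold.

Otherwise, take $\psi$ and $\gamma$ from Lemma 3(b). Choose $c\in[a-\frac52\eta^2,\,a-2\eta^2]$ so that the angles
$$\theta_u=c-2\gamma_u$$
all satisfy $|\sin\theta_u|<1$. This excludes only finitely many values of $c$. Note that $0<c<a\le\eta$.

Draw a vertex $U$ with law $(\psi_u^2)$ and set $A=\ell(U)$, so that $A\sim p$. Given $U$, draw $y\in\{-1,1\}$ with mean $\sin\theta_U$. This defines
$$\mu_{j|i}=\mathbb E[\sin\theta_U\mid\ell(U)=i]\in(-1,1).$$

*Means.* We use $|\sin\theta-\theta|\le\theta^2/2$. Only the root has label $j$, so
$$\mu_{j|j}=\sin c\ge c-\eta^2/2\ge a-3\eta^2 .$$
This is (11). By Lemma 3(b), $\mathbb E\theta_U=c-2a$ and $\mathbb E\theta_U^2\le c^2-4ac+4\eta^2\le4\eta^2$. Hence
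$$\mathbb Ey\le c-2a+2\eta^2\le-a. \tag{13}$$

*Information.* Split $\psi$ into the two vectors
$$\phi^+_u=\psi_u\cos\Big(\frac\pi4-\frac{\theta_u}2\Big),\qquad \phi^-_u=\psi_u\sin\Big(\frac\pi4-\frac{\theta_u}2\Big).$$
Then
$$(\phi_u^\pm)^2=\tfrac12\psi_u^2(1\pm\sin\theta_u)=\Pr(U=u,\ y=\pm1).$$
So $\|\phi^\pm\|^2=\Pr(y=\pm1)$, and the label distribution of $\phi^\pm/\|\phi^\pm\|$ is the posterior given $y=\pm1$. By Lemma 2(b),
$$\mathbb EH(p')\ge\sum_\pm(\phi^\pm)^\top B\phi^\pm=\sum_{u,u'}B_{uu'}\psi_u\psi_{u'}\cos(\gamma_u-\gamma_{u'})\ge H(p)-\frac a{\sqrt\tau}.$$
The last step uses $\cos\theta\ge1-\theta^2/2$, Lemma 2(c) and Lemma 3(b). Together with (13), this proves (12). ∎

**Proposition 6.** For every $p^1\in\Delta^\circ$, there is a Bayesian environment with prior $p^1$ in which every learner has Bayesian regret at least $\frac12H(p^1)\sqrt T-\mathcal E$.

*Proof.* Draw $A\sim p^1$. In round $t$, set $\tau=T+K-t+1$ and apply Lemma 5 to $(\tau,p^t)$ for every arm $j$. Draw the rewards $y_{t,j}\in\{-1,1\}$ independently, with means $\mu_{j|A}$. After the round, set
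$$p^{t+1}_i\ \propto\ p^t_i\,\big(1+y_{t,I_t}\,\mu_{I_t|i}\big).$$

The vector $p^t$ stays in $\Delta^\circ$ and depends only on past actions and rewards. So for each value of $A$ this is a valid adaptive adversary. Given the learner's history, $I_t$ is independent of $(A,y_t)$. By Bayes' rule, $p^t$ is therefore the posterior of $A$, whatever the learner's algorithm.

Condition on the learner's history and on $I_t$. By (11) and (5),
$$\mathbb Ey_{t,A}=\sum_ip_i^t\mu_{i|i}\ge\frac{H(p^t)}{2\sqrt\tau}-\frac{3K}\tau .$$
By (12),
$$-\mathbb Ey_{t,I_t}\ge\sqrt\tau\,\big(H(p^t)-\mathbb EH(p^{t+1})\big).$$
Add these and use $\sqrt\tau+1/(2\sqrt\tau)\ge\sqrt{\tau+1}$:
$$\mathbb E(y_{t,A}-y_{t,I_t})\ge\sqrt{\tau+1}\,H(p^t)-\sqrt\tau\,\mathbb EH(p^{t+1})-\frac{3K}\tau .$$
After taking expectations, the sum over $t$ telescopes:
$$\mathbb E\sum_t(y_{t,A}-y_{t,I_t})\ge\sqrt{T+K+1}\,H(p^1)-\sqrt{K+1}\,\beta_K-3K\ln(1+T/K).$$
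Since $\sqrt{K+1}\,\beta_K\le2K$, the right side is at least $\sqrt T H(p^1)-2\mathcal E$. ∎

## 5. Proofs of Theorems 1–3

The Bayesian regret in Proposition 6 is $\sum_ip^1_i\,\mathrm{Reg}_i$, where $\mathrm{Reg}_i$ is evaluated against the adversary used when $A=i$.

**Proof of Theorem 1.** Apply Proposition 4 with $x_1=0$, where $\Phi(T,0)=\beta_K\sqrt T$. Apply Proposition 6 with the uniform prior, where $H=\beta_K$. ∎

**Proof of Theorem 2.** If $v\in\mathcal F$, take $x_1=-\sqrt T\,v$. Then $\Phi(T,x_1)\le0$, and Proposition 4 gives the guarantee.

For the converse, let $p=\nabla_x\Phi(1,-v)\in\Delta^\circ$. The assumed guarantee and Proposition 6 give $\langle p,v\rangle\ge H(p)$. By Lemma 2(c), $\Phi(1,-v)=H(p)-\langle p,v\rangle\le0$. ∎

**Proof of Theorem 3.** The lower bound is Proposition 6.

For the upper bound, condition on the learner's history before round $t$. Set $\tau=T+K-t+1$ and $y=y_t$, and let $p=p^t$ be the posterior. Let $p^{(j)}$ be the posterior after also observing $y_j$.

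Suppose first that $p\in\Delta^\circ$, and choose $x$ with $\nabla_x\Phi(\tau,x)=p$. We claim that
$$\mathbb E[y_j\mid A=j]-\mathbb Ey_j\le\sqrt\tau\,\big(H(p)-\mathbb EH(p^{(j)})\big)+a_j+4\eta_j^2. \tag{14}$$
If $\eta_j>3/4$, this holds because the left side is at most $2$ and $H$ is concave.

If $\eta_j\le3/4$, then (3) and Lemma 3(a) give
$$\langle p^{(j)},x\rangle+\frac{p^{(j)}_jy_j}{p_j}+\sqrt\tau H(p^{(j)})\le\Phi\Big(\tau,x+\frac{y_j}{p_j}e_j\Big)\le\Phi(\tau,x)+y_j+a_j+4\eta_j^2 .$$
We have $\mathbb Ep^{(j)}=p$ and $\mathbb E[p_j^{(j)}y_j]=p_j\,\mathbb E[y_j\mid A=j]$. Taking expectations and using Lemma 2(c) proves (14).

Thompson sampling plays $j$ with probability $p_j$. Averaging (14) with these weights and using (5),
$$\mathbb E(y_{t,A}-y_{t,I_t})\le\Big(\sqrt\tau+\frac1{2\sqrt\tau}\Big)H(p^t)-\sqrt\tau\,\mathbb EH(p^{t+1})+\frac{4K}\tau. \tag{15}$$

This extends to boundary points $p$ by continuity. Indeed, $H$ is finite, concave and upper semicontinuous on a simplex, so it is continuous [18, Theorem 10.2]. Extend $H$ to the nonnegative orthant by homogeneity of degree one. Fix densities $h_i$ of $y_j$ given $A=i$ with respect to a common measure $\nu$, choosing them arbitrarily when $p_i=0$. Then
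$$\mathbb EH(p^{(j)})=\int H(p_1h_1,\dots,p_Kh_K)\,d\nu,$$
which is continuous in $p$ by dominated convergence.

Finally, $\sqrt\tau+\frac1{2\sqrt\tau}\le\sqrt{\tau+1}+\frac18\tau^{-3/2}$ and $H\le2\sqrt K$. So the right side of (15) is at most
$$\sqrt{\tau+1}\,H(p^t)-\sqrt\tau\,\mathbb EH(p^{t+1})+5K/\tau.$$
Summing over $t$, twice the Bayesian regret is at most
$$\sqrt{T+K+1}\,H(p^1)+5K\ln(1+T/K)\le\sqrt T H(p^1)+4\mathcal E.\qquad∎$$

## 6. Pseudo-regret at most $\sqrt{KT}$

The following is a variant of the implicitly normalized forecaster [2, 22]. Its learning rate increases like $(T-t)^{-1/2}$, mirroring the dependence of $\Phi$ on the remaining time.

**Algorithm B.** Let $p^1$ be uniform. In round $t$, put $n=T-t$ and $p=p^t$. Draw $I\sim p$ and set
$$r_i=\sqrt{n/p_i}\quad(i\ne I),\qquad r_I=\frac{\sqrt{1+np_I}-y_{t,I}}{p_I}.$$
If $n\ge1$, then all $r_i$ are positive. In that case put $p^{t+1}_i=n/(r_i+c)^2$, where $c>-\min_ir_i$ is the unique number for which these sum to one.

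**Proof of Theorem 4.** Fix an arm $i$ and define
$$V_t=\sqrt{T-t+1}\,\Big(\frac1{\sqrt{p^t_i}}+\sum_k\sqrt{p^t_k}\Big)\quad(t\le T),\qquad V_{T+1}=0 .$$
In round $t$, put $l_k=\sqrt{np_k}$ for $k\ne I$, and $l_I=\sqrt{1+np_I}+y_{t,I}$. Since $|y_{t,I}|\le1$, we have $r_k,l_k\ge0$ and $r_kl_k\ge n$ for every $k$.

If $n\ge1$, the normalizer $c$ minimizes the convex function $c\mapsto c+\sum_kn/(r_k+c)$. Comparing with $c=0$ gives
$$V_{t+1}=r_i+c+\sum_k\frac n{r_k+c}\le r_i+\sum_k\frac n{r_k}\le r_i+\sum_kl_k .$$
The bound $V_{t+1}\le r_i+\sum_kl_k$ also holds when $n=0$.

By concavity of the square root,
$$m_k:=(1-p_k)\sqrt{np_k}+p_k\sqrt{1+np_k}\le\sqrt{(n+1)p_k}.$$
Given the past and $y_t$, we have $\mathbb E_tr_i=m_i/p_i-y_{t,i}$ and $\mathbb E_tl_k=m_k+p_ky_{t,k}$. Therefore
$$\mathbb E_tV_{t+1}\le V_t-y_{t,i}+\langle p,y_t\rangle .$$
Summing over $t$ gives $2\,\mathrm{Reg}_i\le V_1=2\sqrt{KT}$.

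By Theorem 1, $\lim_TR_{K,T}/\sqrt{KT}=\beta_K/(2\sqrt K)$. This tends to $1$ as $K\to\infty$, so the supremum is $1$. ∎

## 7. Oblivious adversaries

**Proposition 7.** As $K\to\infty$ and $T/K\to\infty$,
$$\big(\tfrac12-o(1)\big)\sqrt{KT}\le R^{\rm obl}_{K,T}\le\sqrt{KT}.$$

*Proof.* The upper bound is Theorem 4. For the lower bound we use the construction of [3] with a time-dependent gap.

Let $A$ be uniform. Given $A$, let the centred rewards be independent signs. Arm $A$ has mean $\varepsilon_t=\sqrt{(K-1)/(T-t+K)}$ in round $t$, and all other arms have mean $0$. Call the law of the interaction $\mathbb P$. Let $\mathbb P_0$ be the law when $A$ is uniform and all means are $0$.

Fix $t$ and put $n=T-t+1$. Restrict both laws to $A$, the history before round $t$, and $I_t$. Since $\mathbb P_0(I_s=A)=1/K$, the chain rule gives
$$\mathrm{KL}(\mathbb P_0\|\mathbb P)=\frac1{2K}\sum_{s<t}\ln\frac1{1-\varepsilon_s^2}\le\frac{K-1}{2K}\sum_{s<t}\frac1{T-s+1}\le\frac{K-1}{2K}\ln\frac Tn .$$
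Let $h$ be the binary entropy in nats. Data processing for the event $\{I_t=A\}$ gives
$$\mathrm{KL}(\mathbb P_0\|\mathbb P)\ge\frac{K-1}K\ln\frac1{\mathbb P(I_t\ne A)}-h(1/K).$$
Hence $\mathbb P(I_t\ne A)\ge\kappa_K\sqrt{n/T}$, where $\kappa_K=e^{-Kh(1/K)/(K-1)}\to1$. It follows that
$$2R^{\rm obl}_{K,T}\ge\sum_t\varepsilon_t\,\mathbb P(I_t\ne A)\ge\kappa_K\sqrt{\frac{K-1}T}\,\sum_{n=1}^T\sqrt{\frac n{n+K-1}} .$$
Each term of the last sum is at least $1-K/(n+K)$. So the sum is at least $T-K\ln(1+T/K)=(1-o(1))T$. ∎

The exact constant for oblivious adversaries remains open.
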